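\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\rot}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cE}{\mathcal E}

\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\begin{center}
\textbf{ON THE FORMATION OF CONICAL POINTS\\ IN 3-D VORTEX PATCHES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{\baselineskip}

\section{Introduction}

\subsection{Abstract}

We consider the Euler system
\begin{equation}\label{E}
\partial_t v+v\cdot\nabla v=-\nabla p,\qquad \dv v=0,\qquad v\cdot n|_{\partial\Omega}=0,
\end{equation}
in a bounded domain $\Omega$ of $\R^3$ or in the whole space. A vortex patch with a $C^{1+\alpha}$ boundary and a $C^\alpha$ vorticity on each side is known to keep this structure for a short time. We show that its boundary can become singular in finite time. For every $\alpha<1/3$, there are axisymmetric patches without swirl, initially bounded by a smooth surface, whose boundary develops a conical point. This happens for perturbations of Hill's spherical vortex that are arbitrarily small in $C^\alpha$. The exponent is sharp: when $\alpha\ge1/3$, axisymmetric patches without swirl stay regular for all time.

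\subsection{Brief history of the problem}

In 1986, A.~Majda \cite{majda} conjectured that the boundary of a vortex patch could lose its smoothness in finite time. In the plane this was disproved by J.-Y.~Chemin \cite{chemin}; see also \cite{bc}. In dimension three, P.~Gamblin and X.~Saint Raymond \cite{gsr} proved that the boundary stays regular for a short time, and A.~Dutrifoy \cite{dut} extended their theorem to bounded domains (see \cite{cs} for Sobolev classes). The results of \cite{gsr,dut} are global for axisymmetric flows without swirl, provided that the vorticity divided by the distance $r$ to the axis is bounded. They leave open whether the boundary of a 3-D patch can become singular. Patch singularities are known for the modified SQG equations in a half-plane \cite{kryz}.

Much has been learnt since about the blow-up of the \emph{vorticity}. T.~Elgindi \cite{elg} found singular swirl-free solutions with $C^\alpha$ vorticity for small $\alpha$, and a multiscale construction was given in \cite{cmz}. In 2026 the whole range $\alpha<1/3$ was reached by S.~Shkoller \cite{shk}, J.~Chen \cite{chen}, Shao--Wei--Zhang--Zhang and Bang--Cheskidov (see \cite{bang} for the last two). For $\alpha\ge1/3$ these flows are global in $\R^3$ \cite{dan,swz}. Outside the swirl-free class, blow-up from smooth data has been obtained by Chen--Hou in presence of a wall, and by OpenAI and Alp\"oge--Buckmaster--Coiculescu without one; see \cite{abc} and the references in \cite{bang}.

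These works do not concern an interface. Moreover the swirl-free examples, as far as we know, all have a plane of symmetry through the singular point. This plane holds the point in place and fixes the sign of the strain. An interface lying in it would stay flat, so this symmetry is not available to us.

\subsection{Notations}

We use cylindrical coordinates $(r,\theta,z)$. The domain $\Omega$ is either $\R^3$, or a smooth, bounded, simply connected domain invariant under rotations about the $z$ axis. All sets and functions are axisymmetric, and all velocity fields have the form $v^re_r+v^ze_z$. We write the vorticity as
\[
\omega=\rot v=-r\,q\,e_\theta .
\]
Then $q$ is transported by the flow $\psi$ of $v$. We denote by $u[f]$ the field given on $\R^3$ by the Biot--Savart law with vorticity $-rfe_\theta$. We set
\[
Jx=\tfrac12 r\,e_r-z\,e_z,\qquad x^0=z\,e_z,\qquad Q(x)=(r^2z)^{-1/3}\,\mathbf 1_{z>0}.
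\]
Finally, $\chi:[0,\infty[\,\to[0,1]$ is a fixed smooth function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$, and $X\asymp Y$ means $Y/C\le X\le CY$.

\subsection{Results}

\begin{definition}
Let $0<\alpha<1$. A swirl-free $C^\alpha$ patch is a compactly supported axisymmetric vorticity, parallel to $e_\theta$, of the form $\omega_i\mathbf 1_P+\omega_e\mathbf 1_{\Omega\setminus\overline P}$, where $\omega_i,\omega_e\in C^\alpha(\R^3)$ and $P\subset\subset\Omega$ is an open set of class $C^{1+\alpha}$.
\end{definition}

We take the following local theory from \cite{gsr} and from \cite[theorem~1 and section~4]{dut}. Such a datum has a unique maximal solution $v\in L^\infty_{\rm loc}([0,T^*[;\Lip)$, and $\omega(t)$ is a swirl-free $C^\alpha$ patch, with $P$ replaced by $\psi(t,P)$, for all $t<T^*$. The estimate
\[
\|v(t)\|_{\Lip}\le C(1+\|\omega(t)\|_{L^\infty})\log\big(e+C_0e^{C_0\int_0^t\|v\|_{\Lip}}\big),
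\]
which does not use any bound on $q$, shows that $\omega$ is unbounded on $[0,T^*[$ if $T^*<\infty$.

\begin{definition}\label{defcone}
Let $p$ be a point of $\partial P$ on the axis, and orient the axis so that $e_z$ points into $P$ at $p$. The patch forms a conical point at $p$ if
\begin{enumerate}
\item $T^*<\infty$, $v$ is bounded on $[0,T^*[\times\Omega$, and $\psi(t,\cdot)$ converges uniformly, as $t\to T^*$, to a homeomorphism $\psi(T^*,\cdot)$;
\item there are $0<c_1<c_2$ such that, the origin being placed at $\psi(T^*,p)$, the surface $\psi(T^*,\partial P)$ lies near the origin in $\{c_1r\le z\le c_2r\}$.
\end{enumerate}
\end{definition}

In particular the final boundary is a topological surface which has no tangent plane at $\psi(T^*,p)$. Here is our main result.

\begin{thm}\label{thm1}
Let $0<\alpha<1/3$. Let $P\subset\subset\Omega$ be a smooth open set whose boundary meets the axis at a point $p$, and let $g_0\in C^\infty(\R^3)$. There is a function $f_0\ge0$, supported in $P\cup\{p\}$ as close to $p$ as we wish, with
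\[
rf_0e_\theta\in C^\alpha(\R^3)\cap C^\infty(\R^3\setminus\{p\}),
\]
such that the patch $\omega_0=-r(g_0+f_0)\mathbf 1_P\,e_\theta$ forms a conical point at $p$.
\end{thm}

Hill's vortex is the case where $P$ is a ball, $g_0=1$ and $f_0=0$. It travels at constant speed, and it is orbitally stable in integral norms \cite{choi}.

\begin{thm}\label{thm2}
For Hill's vortex, $p$ being its front pole, the field $rf_0e_\theta$ in theorem~\ref{thm1} can be taken arbitrarily small in $C^\alpha(\R^3)$.
\end{thm}

The range of exponents cannot be enlarged.

\begin{thm}\label{thm3}
If $1/3\le\alpha<1$, then $T^*=\infty$ for every swirl-free $C^\alpha$ patch.
\end{thm}

For $\alpha\ge 1/3$, theorem~\ref{thm3} removes the hypothesis $\omega_0/r\in L^\infty$ from the global result of \cite{dut}. It is an adaptation to patches and to bounded domains of the results of \cite{dan,swz}. The new statements are theorems~\ref{thm1} and~\ref{thm2}, which show that Majda's conjecture holds in dimension three, in the class of patches of \cite{gsr,dut}.

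Let us say what we do not prove. The initial boundary is smooth, but the initial vorticity inside the patch is only H\"older continuous at the point $p$. By theorem~\ref{thm3} this is unavoidable without swirl, and we say nothing of patches whose vorticity is smooth up to the boundary. Also, we trap the final boundary between two cones, but we do not show that $z/r$ has a limit.

\subsection{Plan of the article}

In section~\ref{form} we reduce theorem~\ref{thm1} to a proposition on the flow near $p$, and we prove the estimates on which this proposition rests. The shape of the boundary at the final time is found in section~\ref{shape}. Theorems~\ref{thm2} and~\ref{thm3} are proved in sections~\ref{hill} and~\ref{global}.

\section{Formation of the singularity}\label{form}

\subsection{Sketch of the proof}\label{sketch}

We follow the particle $p$ and take it as the origin. The function $f_0$ is essentially $z^{-\ep}Q$, restricted to a thin spike around the positive axis. A strain $AJx$ with $A>0$ preserves $Q$, and it opens the slices of the spike one after the other until they fill a half-space. An opened slice, where $q\approx aQ$, contributes an amount of order $a$ to the strain at all smaller scales. About $1/\ep$ dyadic scales contribute comparably, so $A\asymp a/\ep$, while the nonlinear part of the velocity is only $O(a|x|)$. On the plane $z=0$ the vertical component of this nonlinear part is close to $c_0ar$, with $c_0>0$. The slope of the interface thus obeys
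\[
\frac d{dt}\frac zr\approx-\frac32A\,\frac zr+c_0a,
\]
and it settles at a size $\asymp\ep$ at every scale.

The splitting of the velocity into a scale-dependent strain and a remainder comes from Kiselev--\v Sver\'ak \cite{ks} and Elgindi \cite{elg}. Slender vorticity opened by the strain of larger scales appears in \cite{cmz,shk,bang}, and the idea of perturbing from the critical exponent $1/3$ is in \cite{chen}. Our main task is to show, with no plane of symmetry, that $q$ stays close to a multiple of $Q$ at each opened scale up to the final time.

Let $K\ge3$, $\ep>0$, $\delta=\ep^{1/2}$, $\sigma_1\in\R$ and $M\ge1$. With $\sigma=-\log z$, set
\begin{equation}\label{data}
f_0=z^{-\ep}Q\;\chi(z)\;\chi\Big(\frac{2\delta r}z\Big)\;
\chi\Big(\frac rz\,e^{\frac32K(\sigma-\sigma_1)}\Big)\;
(1-\chi)\Big(\frac rz\,e^{M(\sigma+2)}\Big)
\end{equation}
for $z>0$, and $f_0=0$ for $z\le0$. We refer to the last four factors as the first to fourth cut-offs. For small $\ep$, $f_0$ is bounded in $L^1\cap L^{5/2}$ independently of $\sigma_1$ and $M$.

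\begin{prop}\label{prop}
Let $K\ge3$, let $\ep$ be small enough depending on $K$, and let $M$ be large enough depending on $K,\ep,\sigma_1$. Suppose that $f$ is transported from $f_0$, on a bounded interval $[0,T[$, by a divergence-free field
\begin{equation}\label{w}
w=u[f]-u[f](0)+\beta(t)Jx+E\ \in L^\infty_{\rm loc}([0,T[;\Lip(\R^3)).
\end{equation}
Suppose that $E$ is differentiable at the points of the axis, that
\begin{equation}\label{hypE}
|E(x)|\le B|x|,\quad |E(x)-E(x^0)|\le Br,\quad BT\le\ep,\quad b\le\beta\le2b,
\end{equation}
and that we are in one of the cases
\[
{\rm(I)}\ \ b=0,\ \ \ep^{-2}\le B\le e^{\ep\sigma_1};\qquad
{\rm(II)}\ \ b=\ep^{-3},\ \ B\le1,\ \ \sigma_1\le-1.
\]
Then the following holds, with $C=C(K)$ and $\rho=\rho(K,\ep)$.
\begin{enumerate}
\item One has $T\le Ce^{-\ep\sigma_1}$. In case {\rm(II)}, $T\le 2K|\sigma_1|/b+C$.
\item The support of $f$ stays in $\{|x|\le\rho\}$.
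\item Suppose that $rf$ is unbounded. Then no trajectory of $w$ other than the origin tends to $0$ as $t\to T$. Every trajectory that starts close enough to $0$ with $|z|\le\ep r$ has a limit, as $t\to T$, in $\{\ep r/C\le z\le C\ep r\}$.
\end{enumerate}
\end{prop}

Let us deduce theorem~\ref{thm1}; case (II) will serve for theorem~\ref{thm2}. Fix $K$ with $1/K\le 1/3-\alpha$, then $\ep$. The field $\omega'=-rf_0e_\theta$ is smooth away from the origin, thanks to the fourth cut-off. On its support,
\[
|\omega'|+r|\nabla\omega'|\le C_\ep\, r^{1/3}z^{-1/3-\ep},\qquad r\le2e^{\frac32K\sigma_1}z^{1+\frac32K}.
\]
Hence $|\omega'|+r|\nabla\omega'|\le C_\ep\kappa r^\alpha$, and
\begin{equation}\label{holder}
\|\omega'\|_{C^\alpha}\le C_\ep\kappa,\qquad\text{where }\kappa=e^{\frac32K(\frac13-\alpha)\sigma_1}.
\end{equation}

Put $p$ at the origin. After a large dilation, which preserves (\ref E), we may assume that $P$ contains $\{0<z\le2,\ z\ge\delta r\}$ and that $\Omega$ contains the $10\rho$-neighbourhood of $P$. Write $q=f+g$, where $f$ and $g$ are transported from $f_0$ and $g_0\mathbf 1_P$. Then
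\[
v=u[f]+u[g]+\nabla\pi,
\]
where $\pi$ is harmonic with Neumann datum $-u[q]\cdot n$. As long as no point of $P$ has moved by more than $\rho$, the derivatives of $\pi$ are bounded independently of $\sigma_1$, and so is $v$, by (\ref{ubound}) below. This situation therefore lasts until $\min(T^*,T_0)$, with $T_0>0$ independent of $\sigma_1$.

In the frame of $\psi(t,p)$ the velocity has the form (\ref w) with $\beta=0$. By lemma~\ref{lembdd} below, $E$ is differentiable on the axis and satisfies the first two bounds of (\ref{hypE}) for $|x|\le6\rho$, with $B$ independent of $\sigma_1$. To obtain a field on $\R^3$, write $E=\rot(r\varphi e_\theta)$ with $\varphi=\int_0^1\xi E^z(\xi r,z)\,d\xi$, and replace $E$ by
\begin{equation}\label{cutE}
\rot\big(\chi(|x|/3\rho)\,r\varphi\,e_\theta\big).
\end{equation}
This multiplies $B$ by an absolute constant. It changes nothing for $|x|\le3\rho$, where $f$ is supported. We may assume $B\ge\ep^{-2}$. For $\sigma_1$ large, we apply case (I) with $T=\min(T^*,T_0,\ep/B)$, and the first conclusion forces $T=T^*$. So $\omega$ is unbounded; as $rg$ is bounded, the third conclusion applies.

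Since $v$ is bounded, $\psi$ extends continuously to $t=T^*$. Now $q_0$ is bounded outside any neighbourhood of $p$. Hence, outside any ball centred at $\psi(t,p)$, $\omega(t)$ is bounded and $v(t)$ is log-Lipschitz, uniformly for $t<T^*$. So two trajectories can meet at time $T^*$ only at $\psi(T^*,p)$, and the third conclusion excludes this. Thus $\psi(T^*,\cdot)$ is a homeomorphism. The points of $\psi(T^*,\partial P)$ near $\psi(T^*,p)$ then come from points of $\partial P$ near $p$, where $|z|\le\ep r$. This proves theorem~\ref{thm1}.

\subsection{Static estimates}

Let $x$ and $y$ have coordinates $(r,z)$ and $(r',z')$, and set
\[
d_\pm^2=(r\pm r')^2+(z-z')^2 .
\]
The mean of $|x-y|^{-2}$ over the angle of $y$ is $1/(d_-d_+)$, and $r'\le d_+$. Since $1/d_-$ is locally in $L^{5/3}$, the Biot--Savart law gives
\begin{equation}\label{ubound}
|u[f](x)|\le C\int\frac{|f(y)|}{d_-}\,dy\le C(1+r)\|f\|_{L^1\cap L^{5/2}}.
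\end{equation}
In particular $u[f]$ is continuous when $f\in L^1\cap L^{5/2}$. Next, the kernel $k(X)=X/|X|^3$ satisfies
\[
|k(X)-k(Y)|\le C|X-Y|\,\big(|X|^{-2}|Y|^{-1}+|X|^{-1}|Y|^{-2}\big),
\]
and $r'\le|x^0-y|$. Hence
\begin{equation}\label{udiff}
|u[f](x)-u[f](x^0)|\le Cr\int|f(y)|\big(|x-y|^{-2}+|x^0-y|^{-2}\big)\,dy .
\end{equation}
On the axis, $u[f]=-\frac{e_z}{4\pi}\int f\,r'^2|x-y|^{-3}dy$. So the part of $f$ outside the ball of radius $e^{-s}$ creates at the origin the velocity gradient $A_f(s)J$, where
\[
A_f(s)=\frac3{4\pi}\int_{|y|>e^{-s}}f(y)\,\frac{r'^2z'}{|y|^5}\,dy .
\]
From now on $s=-\log|x|$. We define the remainder
\[
R_f(x)=u[f](x)-u[f](0)-A_f(s)Jx .
\]
We measure $f$ on the shells $D_s=\{e^{-s-1}<|y|\le e^{-s}\}$ by
\begin{gather*}
[f]_s=e^{s/5}\|f\|_{L^{5/2}(D_s)}+e^{-s/4}\sup_{D_s\cap\{r\le2z\}}r^{3/4}|f|,\\
N_f(s)=\sum_{j\in\mathbb Z}e^{-|j|}[f]_{s+j}.
\end{gather*}
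Note that $[Q]_s$ is a finite constant, and that $D_s$ contributes at most $C[f]_s$ to $|A_f|$.

\begin{lem}\label{lemstat}
One has $|R_f(x)|\le C|x|N_f(s)$. If $r\le z$, then also
\[
|R_f^r(x)|+|u[f]^z(x)-u[f]^z(x^0)|\le Cr\,N_f(s).
\]
\end{lem}

\begin{proof}
By scaling and linearity, we may assume that $|x|=1$ and that $f$ is supported in a single shell $D_j$.

If $j\le-3$, the second derivatives of $u[f]$ on the unit ball are bounded by $C\int|f||y|^{-3}\le Ce^{j}[f]_j$. Both estimates follow from Taylor's formula.

If $j\ge3$, then $A_f(0)=0$. The integrals in (\ref{ubound}), at $x$ and at $0$, are at most $Ce^{-j}[f]_j$, and so is the one in (\ref{udiff}) when $r\le z$.

If $|j|\le2$, then $|A_f(0)|\le C[f]_j$, and the first estimate follows from (\ref{ubound}). For the second we use (\ref{udiff}). The points $y$ with $r'>2z'$ stay away from $x$ and $x^0$. At the others $|f|\le C[f]_jr'^{-3/4}$, and $\int_{D_j}r'^{-3/4}|X-y|^{-2}dy$ is bounded uniformly in $X$, as one sees by integrating first in $z'$.
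\end{proof}

Summing over the shells defines $R_f$ whenever $N_f$ is finite, with the same bounds on $R_f$ and $R_f^r$. In particular $R_Q$ is defined, and it is homogeneous of degree one. Let
\[
c_0=\frac3{4\pi}\int_{S^2}Q\,r^2z>0 .
\]

\begin{lem}\label{lemQ}
The field $R_Q$ is continuous, and
\begin{gather}
\frac{2R_Q^r}r+\frac{R_Q^z}z=-c_0+O\big((r/z)^{1/3}\big)\quad\text{for }r\le z,\label{Qaxis}\\
R^z_Q(r,0)=c_0\,r.\label{Qplane}
\end{gather}
\end{lem}

\begin{proof}
In the unit ball, the field $U=R_Q+c_0s\,Jx$ differs from $u[Q\mathbf 1_{|y|\le1}]$ by the gradient of a harmonic function. So $U$ is continuous and divergence-free, and its curl is $-rQe_\theta$.

This curl is locally $C^{1/3}$ in $\{z>0\}$, so $R_Q$ is locally $C^{1+1/3}$ there. The left side of (\ref{Qaxis}) is thus $C^{1/3}$ and homogeneous of degree zero. On the axis it equals $\dv R_Q=-c_0\nabla s\cdot Jx=-c_0$.

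In $\{z<0\}$, the function $U^z=R_Q^z+c_0z\log|x|$ is harmonic. So is
\[
V=z\log(|x|-z)+|x|,
\]
since $\partial_z^2V=-1/|x|$ and $r\partial_rV=|x|+z$. The difference $U^z-c_0V$ is harmonic, axisymmetric, homogeneous of degree one and regular on the negative axis. By Legendre's equation it is a multiple of $z$. Letting $z\to0$ gives (\ref{Qplane}).
\end{proof}

\begin{lem}\label{lembdd}
Let $g\in L^1\cap L^\infty$ and $E_g=u[g]-u[g](0)-A_g(+\infty)Jx$. Then $|A_g(+\infty)|\le C$ and, for $|x|\le1$,
\[
|E_g(x)|\le C|x|^{3/2},\qquad |E_g(x)-E_g(x^0)|\le C|x|^{1/2}r,
\]
where $C$ depends only on $\|g\|_{L^1\cap L^\infty}$.
\end{lem}

\begin{proof}
The part of $g$ in $\{|y|\ge2\}$ is handled by Taylor's formula. For the other part, $[g]_s\le Ce^{-s}$, so
\[
N_g(s)+|A_g(s)-A_g(+\infty)|\le Ce^{-s/2}\quad\text{for }s\ge0 .
\]
We apply lemma~\ref{lemstat} and its mirror image in $z$. When $|z|\le r$, the second bound follows from the first.
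\end{proof}

By translation and scaling, lemma~\ref{lembdd} applies in any ball centred on the axis.

\subsection{Dynamic estimates}

We now work under the hypotheses of proposition~\ref{prop}. The constants $C$, and those implied by $O$ and $\asymp$, depend only on $K$. We set
\[
h(\sigma)=e^{\ep\sigma},\qquad \nu=\ep^{1/40},\qquad L=\ep^{-1/4},\qquad \ell=\log(1/\ep).
\]

\subsubsection{The a priori assumptions}

The particle starting on the axis at height $e^{-\sigma}$ is at height $e^{-S(t,\sigma)}$ at time $t$. Let $\Sigma(t,\cdot)$ be the inverse of $S(t,\cdot)$. For a point $x$ we write $\Sigma(x)=\Sigma(t,-\log|x|)$. Put
\[
G(t,\sigma)=S(t,\sigma)-\sigma-K(\sigma-\sigma_1).
\]
Let $t_\sigma$ be the first time when $G(t,\sigma)\ge0$, with $t_\sigma=\infty$ if there is none. We call the label $\sigma$ \emph{active} when $t\ge t_\sigma$. We set
\[
\gamma(t,\sigma)=h(\sigma)(t-t_\sigma)_+,\qquad
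\bar m=(1+c_0\gamma/3)^{-3},\qquad a=h\,\bar m^{1/3}.
\]
Thus $\partial_t\log\bar m=-c_0a$ for active labels, and $\bar m=1$ for the others.

A particle starting from $(r_0,z_0)$ is \emph{incoming} at time $t$ if $z\ge\delta r$ on $[0,t]$. Its label is $\sigma=-\log z_0$, and we set
\[
\tau=\frac rz,\qquad m=\frac{r^2z}{r_0^2z_0}.
\]
Since $f$ vanishes near the positive axis, $w$ and its flow are differentiable there. Incompressibility then gives $m\to1/\partial_\sigma S$ as $r_0\to0$.

Let
\[
\gamma_0=\frac{6e}{c_0}(4K+6)^{1/3},\qquad
\cE(t,\sigma)=\nu\,e^{\Lambda\min(\gamma,\gamma_0)},
\]
where $\Lambda=\Lambda(K)$ will be chosen in section~\ref{flux}. No constant $C$ will depend on $\Lambda$, and $\ep$ is chosen after $\Lambda$. In particular $\cE$ is as small as we wish. We assume that the following holds on an interval $[0,T_1]\subset[0,T[$.

\begin{itemize}
\item[(A1)] $G(t,\sigma)\ge-1$ for every active label.
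\item[(A2)] For every incoming particle,
\[
|\log m-\log\bar m(t,\sigma)|\le\cE(t,\sigma),\qquad |\Sigma(x^0)-\sigma|\le1 .
\]
\item[(A3)] If a particle satisfies $|z|\le3\delta r$ at a time $t'$, then for $t\ge t'$, with $\lambda=\log(r(t)/r(t'))$,
\begin{gather*}
|z/r|(t)\le|z/r|(t')+\delta,\qquad\lambda\ge-1,\\
-1\le\Sigma(x(t'))-\Sigma(x(t))\le7\lambda+1 .
\end{gather*}
\end{itemize}

We shall recover these inequalities with a uniform margin. This will prove them on $[0,T[$. Indeed they hold at $t=0$. On a compact time interval $w$ is Lipschitz and the active labels are bounded above, so all the quantities involved are Lipschitz in time, uniformly with respect to the particle.

\subsubsection{The active labels}

By (A2),
\begin{equation}\label{dS}
\tfrac12\bar m^{-1}\le\partial_\sigma S\le2\bar m^{-1}.
\end{equation}
So $\partial_\sigma G\le1-K\le-2$ wherever $\gamma=0$. Hence $\max_{t'\le t}G(t',\sigma)$ decreases in $\sigma$, with slope at most $-2$, wherever it is negative. The active labels therefore form an interval $]-\infty,\sigma_*(t)]$, with $\sigma_*(0)=\sigma_1$, and
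\begin{equation}\label{inactive}
G(t,\sigma)\le-2(\sigma-\sigma_*)\quad\text{for }\sigma\ge\sigma_* .
\end{equation}

Let $\sigma\ge\sigma_1$ and $t_\sigma\le t\le\min(t_{\sigma+1/\ep},T_1)$. Then $G(t,\sigma+1/\ep)\le0$, while $G(t,\sigma-1/\ep)\ge-1$ by (A1). Using (\ref{dS}) on $[\sigma-1/\ep,\sigma]$, we get
\[
\frac1{2\ep}\Big(\frac{c_0h(\sigma)(t-t_\sigma)}{3e}\Big)^3
\le S(t,\sigma+1/\ep)-S(t,\sigma-1/\ep)\le\frac{2K+3}\ep .
\]
So $h(\sigma)(t-t_\sigma)\le\gamma_0/2$. Applying this to the labels $\sigma+j/\ep$ and summing a geometric series, we obtain
\begin{equation}\label{age}
T_1\le\gamma_0/h(\sigma_1),\qquad\gamma(t,\sigma)\le\gamma_0\quad\text{for all }\sigma .
\end{equation}
Consequently
\begin{equation}\label{comp}
m\asymp1,\qquad a\asymp h,\qquad 1/C\le\partial_s\Sigma\le2,\qquad|\partial_\sigma G|\le C .
\end{equation}

\subsubsection{Estimation of the velocity}

Define
\[
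\hat h=h(\min(\sigma,\sigma_*)),\qquad H=\hat h\,e^{-(\sigma-\sigma_*)_+/8},\qquad \Gamma=b+\hat h/\ep .
\]
At a point $x$, or on a shell $D_s$, these functions are evaluated at the label $\Sigma(t,s)$. Note that $|\partial_s\log H|\le1/4$. We write $A=\beta+A_f(s)$, so that
\[
w=AJx+R_f+E .
\]

\begin{lem}\label{lemvel}
One has
\begin{gather}
N_f\le CH,\qquad [f\mathbf 1_{z\le3\delta r}]_s\le C\nu H,\label{N}\\
\Gamma/C-B\le A\le C\Gamma,\qquad\text{hence}\qquad H\le C\ep(A+B).\label{A}
\end{gather}
\end{lem}

\begin{proof}
For an incoming particle, $Q(r_0,z_0)=m^{1/3}Q(x)$. So
\begin{equation}\label{fform}
f=h(\sigma)\,m^{1/3}\,Q(x)\times(\text{the four cut-offs}).
\end{equation}
Moreover, by (A2) and (\ref{comp}),
\begin{gather}
\frac{r_0}{z_0}=m^{-1/2}\tau\Big(\frac z{z_0}\Big)^{3/2}\asymp\tau\,e^{-\frac32(S(t,\sigma)-\sigma)},\label{aspect}\\
\sigma-C\log(2+\tau)\le\Sigma(x)\le\sigma+1 .\label{label}
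\end{gather}
The argument of the third cut-off is thus $\asymp\tau e^{-\frac32G(t,\sigma)}$. By (\ref{inactive}), an incoming particle with $f\neq0$ and $\sigma>\sigma_*$ satisfies
\begin{equation}\label{thin}
\tau\le Ce^{-3(\sigma-\sigma_*)} .
\end{equation}

\paragraph{The region $z>3\delta r$.}
By (A3), a particle in this region has always satisfied $z>2\delta r$. It is incoming, and its second cut-off equals $1$. Where $f\ne0$, (\ref{label}) and (\ref{thin}) give $h(\sigma)\le CH\tau^{-1/12}$ if $\tau\le2$, and $h(\sigma)\le CH$ if $\tau\ge2$. So (\ref{fform}) yields $[f\mathbf 1_{z>3\delta r}]_s\le CH$.

\paragraph{The region $z\le3\delta r$.}
Here we have no pointwise description of $f$, and we count volumes instead. Consider a particle in $D_s$ with $f\ne0$ and $z\le3\delta r$. Let $t'$ be the first time when $z\le3\delta r$. At time $t'$ the particle is incoming and $\tau\asymp1/\delta$, so $\sigma\le\sigma_*$ by (\ref{thin}). From (A3), (\ref{comp}) and (\ref{label}) we get
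\[
r_0^2z_0\asymp\delta e^{-3s-3\lambda},\qquad
-2\le\sigma-\Sigma(x)\le C\ell+7\lambda,\qquad\lambda\ge-1 .
\]
In particular $h(\sigma)\le CHe^{7\ep\lambda}$. In the variables $\sigma$ and $\phi=r_0^2z_0$, the volume element is $\pi\,d\phi\,d\sigma$, and $f_0\le h(\sigma)\phi^{-1/3}$. The flow preserves volume. Sorting the particles by the integer part $j$ of $\lambda$, we obtain
\begin{align*}
\int_{D_s\cap\{z\le3\delta r\}}f^{5/2}
&\le CH^{5/2}\sum_{j\ge-1}(\delta e^{-3s-3j})^{1/6}(\ell+j)\,e^{C\ep j}\\
&\le CH^{5/2}e^{-s/2}\delta^{1/6}\ell .
\end{align*}
As $\delta^{1/15}\ell^{2/5}\le C\nu$, this proves (\ref N).

\paragraph{The strain.}
Summing over the outer shells gives $|A_f|\le C\hat h/\ep$. So $\partial_tS(t,0)\le C(b+1/\ep+B)$. With (\ref{age}) and (\ref{comp}), it follows that
\begin{equation}\label{Sbound}
S(t,\sigma)\le M_0+C\sigma\quad\text{for }\sigma\ge0,
\end{equation}
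where $M_0$ depends only on $K,\ep,\sigma_1$. By (\ref{aspect}), if $M$ is large enough, the fourth cut-off equals $1$ for all incoming particles with $\sigma\ge0$ and $\tau\ge\ep$. This is our only requirement on $M$.

Let $c=c(K)$ be small. At the points where $c\le r/z\le2c$ and $C\le\Sigma(x)\le\sigma_*-C$, all four cut-offs now equal $1$, by (A1). So $f\ge HQ/C$ there. These points contribute at least $\hat h/(C\ep)-C/\ep$ to $A_f$. Negative contributions come only from $z<0$, and by (\ref N) their sum is at most $C\nu\hat h/\ep$. Therefore
\[
A_f\ge\hat h/(C\ep)-C/\ep .
\]
The term $C/\ep$ is at most $B$ in case (I) and at most $b/2$ in case (II). This proves (\ref A).
\end{proof}

\subsubsection{Estimation of the trajectories}

We use lemmas~\ref{lemstat} and~\ref{lemvel} repeatedly. Recall that $BT\le\ep$.

\paragraph{On the axis.}
We have $\partial_tG=\partial_tS=A+O(H+B)$, so
\begin{equation}\label{dG}
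\Gamma/C-CB\le\partial_tG\le C(\Gamma+B).
\end{equation}
Thus $G\ge-C\ep$ for active labels, which improves (A1).

For labels $\sigma\ge\sigma_1$ we have $B\le\ep\Gamma$ in both cases. Let $\sigma_1\le\sigma<\sigma'\le\sigma+1$. At time $t_\sigma$ we have $G(t_\sigma,\sigma)=0$, and $\gamma=0$ for all larger labels, so $-G(t_\sigma,\sigma')\asymp\sigma'-\sigma$. After that time, $\partial_tG(t,\sigma')\asymp b+h(\sigma)/\ep$. It follows that $\sigma_*$ is Lipschitz and that
\begin{equation}\label{front}
\dot\sigma_*\asymp b+h(\sigma_*)/\ep,\qquad\text{hence}\qquad|\partial_\sigma\gamma|\le C\ep .
\end{equation}

\paragraph{Near the plane.}
Along any trajectory, $\frac d{dt}\Sigma(x)=\partial_s\Sigma\,(\dot s-\partial_tS)$, that is,
\begin{equation}\label{dSigma}
\frac d{dt}\Sigma(x)=-\partial_s\Sigma\,\Big(\frac32A\frac{r^2}{|x|^2}+O(H+B)\Big).
\end{equation}
While $|z|\le r$ we also have
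\[
\frac d{dt}\log r=\frac A2+O(H+B),\qquad
\frac d{dt}\frac zr=-\frac32A\,\frac zr+O(H+B).
\]
By (\ref A), $\frac d{dt}|z/r|\le CB$ whenever $|z/r|\ge C\ep$. For the same reason,
\[
\frac d{dt}\log r\ge-CB,\qquad -CB\le-\frac d{dt}\Sigma(x)\le7\frac d{dt}\log r+CB .
\]
So in the situation of (A3),
\begin{equation}\label{slope}
|z/r|(t)\le|z/r|(t')+C\ep,
\end{equation}
and the other inequalities of (A3) hold with $C\ep$ in place of $1$. This improves (A3).

\paragraph{Incoming particles.}
Here $\tau\le1/\delta$, and $\ep/\delta$ is small. So
\[
\frac d{dt}\log\tau=\frac32A+O\big((H+B)(1+\tau)\big)\ge\frac H{C\ep}-\frac{CB}\delta .
\]
Multiplying by $\tau^{1/3}+\tau$ and integrating, we find
\begin{equation}\label{passage}
\int_0^tH\,(\tau^{1/3}+\tau)\,dt'\le C\ep^{1/2}.
\end{equation}
Next,
\[
|w^z(x)-w^z(x^0)|\le C(H+B)\,r .
\]
For $\tau\le1$ this is the second estimate of lemma~\ref{lemstat}. For $\tau\ge1$ it follows from the first one, because $O(\log2\tau)$ shells separate $x$ from $x^0$ and $H$ varies on them by a factor $O(\tau^{1/4})$. Therefore $|\frac d{dt}\Sigma(x^0)|\le C(H+B)\tau$, and (\ref{passage}) gives
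\[
|\Sigma(x^0)-\sigma|\le C\ep^{1/2}.
\]
This improves the second half of (A2).

\subsubsection{Estimation of $m$}\label{flux}

We call a label \emph{developed} at time $t$ if $\sigma\ge L$ and $G(t,\sigma)\ge L$.

\begin{lem}\label{lemdev}
If $\sigma$ is developed and $|\Sigma(t,s)-\sigma|\le2$, then, with the constant $a=a(t,\sigma)$,
\[
N_{f-aQ}(s)\le C\,h(\sigma)\,\cE(t,\sigma).
\]
\end{lem}

\begin{proof}
We have $[f-aQ]_{s+j}\le Ch(\sigma)e^{|j|/4}$. So the shells with $|j|>\ell$ contribute $O(\nu h(\sigma))$. Let $|j|\le\ell$; then $H\le Ch(\sigma)$ on $D_{s+j}$. We cut this shell into three parts.

On $\{z\le3\delta r\}$ we use (\ref N) and $[Q\mathbf 1_{z\le3\delta r}]\le C\delta^{1/15}$. On $\{r\le\ep z\}$ we use $f\le Ch(\sigma)Q$ and $[Q\mathbf 1_{r\le\ep z}]\le C\ep^{1/12}$. Both parts contribute $O(\nu h(\sigma))$.

In the remaining part the particles are incoming, and their labels satisfy $|\sigma'-\sigma|\le C\ell$ by (\ref{label}). So $\sigma'\ge L/2$ and $G(t,\sigma')\ge L/2$, and all four cut-offs equal $1$. By (\ref{front}), the logarithms of $h$, $\bar m$ and $\cE$ differ by at most $\nu$ between $\sigma$ and $\sigma'$. Then (\ref{fform}) and (A2) give $|f-aQ|\le C\cE(t,\sigma)\,aQ$.
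\end{proof}

The time spent by a label before it is developed is negligible:
\begin{equation}\label{undev}
\int_{\{t\,:\ \sigma\text{ is not developed}\}}H(t,\sigma)\,dt\le C\ep^{3/4}.
\end{equation}
Indeed, the integral over $t\le t_\sigma$ is $O(\ep)$, because $h(\sigma_*)\le C\ep\dot\sigma_*$. The integral from $t_\sigma$ to the last time when $G\le L$ is $O(\ep L)$, because $H\le C\ep(\partial_tG+CB)$ by (\ref{dG}). It remains to see that $\gamma\le C\ep$ when $\sigma\le L$. In case (I) this holds since $T\le\ep$. In case (II), (\ref{front}) gives $\dot\sigma_*\ge(bh(\sigma_*)/\ep)^{1/2}/C$, so
\[
\gamma(t,\sigma)\le Ch(\sigma)\int_\sigma^\infty\Big(\frac\ep{b\,h(\sigma')}\Big)^{1/2}d\sigma'
\le C\Big(\frac{h(\sigma)}{b\ep}\Big)^{1/2}\le C\ep .
\]

Now take an incoming particle, of label $\sigma$. The strain does not appear in the evolution of $m$:
\[
\frac d{dt}\log m=\frac{2R_f^r}r+\frac{R_f^z}z+O(B/\delta).
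\]
Let $Y=\log m-\log\bar m(t,\sigma)$, so that $Y(0)=0$. We distinguish three situations.
\begin{itemize}
\item If $\tau\ge1$, then $|\dot Y|\le C(H\tau+B/\delta)$. Here we use that $h(\sigma)\le CH$ when $\sigma$ is active, by (\ref{label}).
\item If $\tau\le1$ and $\sigma$ is not developed, then $|\dot Y|\le C(H(t,\sigma)+B/\delta)$.
\item If $\tau\le1$ and $\sigma$ is developed, then $|\Sigma(x)-\sigma|\le2$. We write $R_f=aR_Q+R_{f-aQ}$. By (\ref{Qaxis}), the first term gives $-c_0a+O(H\tau^{1/3})$, and $-c_0a$ is exactly $\partial_t\log\bar m$. By lemmas~\ref{lemstat} and~\ref{lemdev},
\[
|\dot Y|\le C\big(h(\sigma)\cE+H\tau^{1/3}+B/\delta\big).
\]
\end{itemize}
For active labels, $h\cE=\partial_t\cE/\Lambda$ by (\ref{age}). Integrating, and using (\ref{passage}) and (\ref{undev}), we get
\[
|Y|\le C\ep^{1/2}+\frac C\Lambda\,\cE(t,\sigma).
\]
We choose $\Lambda=4C$, and then $\ep$ small. This gives $|Y|\le\cE/2$, which improves the first half of (A2). Hence (A1)--(A3), and all their consequences, hold on $[0,T[$.

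\subsubsection{The lifespan and the support}

The bound $T\le Ce^{-\ep\sigma_1}$ is (\ref{age}). In case (II), $G(0,0)=-K|\sigma_1|$ and $\partial_tG(t,0)\ge b-C/\ep\ge b/2$. So the label $0$ cannot stay inactive beyond the time $2K|\sigma_1|/b$, and (\ref{age}) gives $T\le2K|\sigma_1|/b+\gamma_0$.

By (\ref{ubound}),
\begin{equation}\label{wbound}
|w|\le C_\ep(1+|x|)+B|x| .
\end{equation}
In case (I), $T\le1$, so Gronwall's lemma bounds the support of $f$. In case (II), the particles with $f\ne0$ have labels $\sigma>-1$. By (\ref{thin}), they are incoming with $\tau\le C$ until the time $t_{-1}$. By (A2) and (\ref{dG}), they satisfy $z\le C$ until then. The remaining time is at most $C$ by (\ref{age}), and we use (\ref{wbound}) again. This proves the first two conclusions of proposition~\ref{prop}.

\section{The boundary at the final time}\label{shape}

We now prove the third conclusion of proposition~\ref{prop}. By (\ref{wbound}), the flow of $w$ extends continuously to $t=T$.

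On the support of $f$ we have $z\ge-r$, so $|w^r|/r\le C(\Gamma+B)$ there. If $\sigma_*$ were bounded, $rf$ would be bounded too. Hence $\sigma_*\to\infty$, and (\ref{front}) gives
\begin{equation}\label{rate}
T-t\asymp1/h(\sigma_*(t))\quad\text{for $t$ close to $T$.}
\end{equation}

\subsection{No particle reaches the origin}

Along any trajectory other than the origin, (\ref{dSigma}), (\ref A) and (\ref{front}) give
\[
\frac d{dt}\Sigma(x)\le C(H+B)\le C\ep\,\min\big(1,e^{-\ep(\sigma_*-\Sigma(x))}\big)\,\dot\sigma_*+CB .
\]
Using the first term of the minimum, we see that $\Sigma(x)-\sigma_*/2$ is bounded above. The second term then shows that the right side is integrable up to $T$. So $\Sigma(x)$ is bounded above, and by (\ref{Sbound}) so is $s=-\log|x|$.

\subsection{The slope}

Take a trajectory that starts near the origin with $|z|\le\ep r$. By (\ref{slope}), $|z/r|\le C\ep$ on $[0,T]$. This is the required upper bound.

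For the lower bound, write $\sigma(t)=\Sigma(x(t))$. By (\ref{dSigma}) this function has a limit $\sigma_T$. By (\ref{Sbound}) and the continuity of the flow, $\sigma_T$ is as large as we wish if the starting point is close enough to the origin. The constants $b$ and $B$ are then negligible compared with $h(\sigma_T)$.

Let $t'=T-c/h(\sigma_T)$, where $c=c(K)$ is small. Since $|\dot\sigma|\le Ch(\sigma)/\ep$, we have $|\sigma(t)-\sigma_T|\le1/\ep$ on $[t',T[$. By (\ref{rate}), $\sigma_*(t')\ge\sigma_T+2/\ep$. So, by (\ref{front}), each label $\sigma(t)$ with $t\ge t'$ became active at least a time $1/(Ch(\sigma_T))$ before $t'$. Then (\ref{dG}) gives
\[
G(t,\sigma(t))\ge1/(C\ep)\ge L .
\]
Thus $\sigma(t)$ is developed, and $A\asymp h(\sigma_T)/\ep$, on the whole of $[t',T[$.

Lemmas~\ref{lemstat} and~\ref{lemdev}, with (\ref{Qplane}) and the continuity of $R_Q$, now give
\[
R_f^z/r=(c_0+o(1))\,a,
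\]
where $o(1)$ tends to $0$ with $\ep$, uniformly. As $a\asymp\ep A$, we obtain, for some $c'=c'(K)>0$,
\[
\frac d{dt}\frac zr=-\frac32A\,\frac zr+\frac{R_f^z}r-\frac zr\,\frac{R^r_f}r+O(B)
\ge-\frac32A\Big(\frac zr-c'\ep\Big).
\]
Finally $\int_{t'}^TA\,dt\ge1/(C\ep)$. Hence
\[
\frac zr(T)\ge c'\ep-C\ep\,e^{-1/(C\ep)}\ge\frac{c'\ep}2 .
\]
This completes the proofs of proposition~\ref{prop} and theorem~\ref{thm1}.

\section{Application to Hill's vortex}\label{hill}

We prove theorem~\ref{thm2}. Fix $K$ and $\ep$ as in section~\ref{sketch}, and let $b=\ep^{-3}$. Let $v_H$ be Hill's vortex of radius one, travelling in the direction $-e_z$ with speed $W$, and let $-rq_He_\theta$ be its vorticity. By a change of the unit of time we may assume that $3W=\frac54b$.

In coordinates attached to the centre of the ball, the velocity relative to the ball is
\[
-\tfrac32W\big(rz\,e_r+(1-2r^2-z^2)e_z\big)\ \text{ inside},\qquad
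W\nabla\Big(z+\frac z{2|x|^3}\Big)\ \text{ outside}.
\]
Its gradient at the front pole $(0,-1)$ is $3WJ$. The eigenvalues of its symmetric gradient inside the ball are $-\frac32Wz$ and $\frac34Wz\pm\frac94W|x|$. Outside, with $\zeta=z/|x|$, they are $\frac W2|x|^{-4}$ times $-3\zeta$ and $\frac32\zeta\pm\frac32(4+5\zeta^2)^{1/2}$. All have modulus at most $3W$. The energy inequality therefore gives, for any solution $v$ in our class,
\begin{equation}\label{energy}
\|v(t)-v_H(t)\|_{L^2}\le e^{\frac54bt}\,\|v(0)-v_H(0)\|_{L^2}.
\end{equation}

Put the origin at the front pole. We let $\sigma_1\to-\infty$ and set $\mu=|\sigma_1|^3$. We perturb $q_H(0)$ by $\mu f_0(\mu x)$, with $f_0$ given by (\ref{data}). For large $\mu$ this perturbation is supported in the ball, near the pole, and it tends to $0$ in $L^1\cap L^{5/2}$. By (\ref{holder}), the $C^\alpha$ norm of its vorticity is at most $C_\ep\mu^\alpha\kappa$, which tends to $0$. Moreover
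\[
\|v(0)-v_H(0)\|_{L^2}\le C\|rf_0\|_{L^{6/5}}\le C_\ep\,e^{-3K|\sigma_1|}.
\]
Let $T_2=2K|\sigma_1|/b+C+1$, with the constant $C$ of proposition~\ref{prop}, and let $I=[0,\min(T^*,T_2)[$. By (\ref{energy}),
\[
\|v-v_H\|_{L^2}\le C_\ep e^{-K|\sigma_1|/2}\longrightarrow0\quad\text{uniformly on }I .
\]

Write $q=f+g$, where $g$ is transported from $q_H(0)$. The last estimate shows that $\int(g-q_H)\,\varphi(\cdot-ye_z)\to0$, uniformly in $t\in I$ and $y\in\R$, for every axisymmetric $\varphi\in C_0^\infty(\{r>0\})$. As $g-q_H$ is bounded in $L^1\cap L^\infty$, this extends to $\varphi\in L^1+L^4$. It applies in particular to the kernels $r^2/|x|^3$ and $r^2z/|x|^5$. So $u[g]^z$ and $\partial_zu[g]^z$ converge to $v_H^z$ and $\partial_zv_H^z$, uniformly on the axis and on $I$. Also $u[f]\to0$ uniformly on the axis, by (\ref{ubound}).

The front pole of Hill's vortex is an attracting equilibrium for the relative motion on the axis. Hence $\psi(t,p)$ stays at a distance $o(1)$ from it on $I$. It follows that
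\[
\beta(t):=-\partial_zu[g]^z(\psi(t,p))=\tfrac54b+o(1)\in[b,2b].
\]

We now pass to the frame of $\psi(t,p)$ and dilate by $\mu$. The velocity takes the form (\ref w). By lemma~\ref{lembdd} and the truncation (\ref{cutE}), we can take $B=C_\ep\mu^{-1/2}$, so that $BT_2\to0$. Case (II) of proposition~\ref{prop} applies as long as $f$ is supported in $\{|x|\le3\rho\}$. By its second conclusion, this lasts on the whole of $I$. Its first conclusion gives $T^*<T_2$. By (\ref{ubound}), the support of $q$ and the velocity stay bounded on $I$. We conclude as at the end of section~\ref{sketch}.

\section{Global results}\label{global}

We prove theorem~\ref{thm3}. The starting point is the estimate
\begin{equation}\label{sy}
\frac{|v^r(x)|}r\le C\int_\Omega\frac{|q(y)|}{|x-y|^2}\,dy,
\end{equation}
which is due to Shirota and Yanagisawa \cite{sy} in $\R^3$.

In a bounded domain, regard $r$ as the radial variable of $\R^4$. This turns $\Omega$ into a smooth domain of $\R^5$. Let $\varphi$ solve $\Delta\varphi=q$ there, with zero boundary values. The field $\rot(r\varphi e_\theta)$ is divergence-free, tangent to $\partial\Omega$, and has curl $-rqe_\theta$. It equals $v$, because $\Omega$ is simply connected. So $v^r/r=-\partial_z\varphi$.

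The gradient of the Green function is bounded by $C|X-Y|^{-4}$ (see \cite{gw}). The integral of this kernel over the $3$-sphere $(r',z')$ is at most
\[
C\frac{r'^3}{d_-d_+^3}\le C\frac{r'}{d_-d_+}.
\]
Up to a constant, the right side is the integral of $|x-y|^{-2}$ over the circle $(r',z')$. This proves (\ref{sy}).

Now let $\alpha\ge1/3$. Two points symmetric with respect to the axis lie on the same side of $\partial P$, and $\omega_0$ takes opposite values at them. So $|\omega_0|\le Cr^{1/3}$, that is, $|q_0|\le Cr^{-2/3}$. As $q_0$ has bounded support, it belongs to $L^1\cap L^{3,\infty}$, and these norms are conserved.

Let $X(t)=\exp\int_0^t\|v^r/r\|_{L^\infty}$. Along trajectories $r\le Xr_0$, so
\[
|q|\le CX^{2/3}r^{-2/3},\qquad\|\omega\|_{L^\infty}\le X\|\omega_0\|_{L^\infty}.
\]
In (\ref{sy}), the ball $|x-y|\le X^{-2}$ contributes at most $CX^{2/3}(X^{-2})^{1/3}=C$. Each dyadic shell between the radii $X^{-2}$ and $1$ contributes at most $C\|q\|_{L^{3,\infty}}$. The rest contributes at most $C\|q\|_{L^1}$. Hence
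\[
\frac d{dt}\log X\le C(1+\log X).
\]
So $\omega$ is bounded on bounded time intervals, and $T^*=\infty$.

\end{document}
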